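# Dyer's conjectures on extended weak order for all symmetrizable Kac–Moody Weyl groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dyer conjectured that the biclosed sets of positive roots of a Coxeter group form a complete lattice, and that the maximal chains of this poset come from reflection orders. Both conjectures were known for finite groups, affine groups and groups of rank three. We prove both for the Weyl group of every symmetrizable Kac–Moody algebra. This covers all simply laced, right-angled and universal Coxeter groups of finite rank. The main step is a proof of the conjecture of Barkley and Speyer that every symmetrizable crystallographic root system has a suitable order.

## 1. Introduction

Let $W$ be a Coxeter group of finite rank, with root system $\Phi$, positive roots $\Phi^+$ and simple roots $\Pi$. A root is *between* two distinct positive roots if it is a combination of them with positive coefficients.

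Let $A\subseteq J\subseteq\Phi^+$. We call $A$ *closed* in $J$ if it contains every root of $J$ between two of its elements. It is *coclosed* if $J\setminus A$ is closed, and *biclosed* if it is both. When $J$ is not mentioned, $J=\Phi^+$. Write $\overline X$ for the smallest closed set containing $X$.

The finite biclosed sets are the inversion sets of elements of $W$. So the inclusion order on all biclosed sets, the *extended weak order*, extends the weak order on $W$. The following conjectures of Dyer go back to [D3, Remark 2.12] and [D4, Remark 2.14]; see [D5, §§2.2, 2.5].

**Lattice conjecture.** The closure of a coclosed set is biclosed. Hence the biclosed sets form a complete lattice, in which the join is the closure of the union.

**Conjecture A.** Every maximal chain of biclosed sets is the set of initial sections of a reflection order. Hence every biclosed set is such an initial section.

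Here a *reflection order* is a total order on $\Phi^+$ all of whose initial sections are biclosed.

### Previous results

- For finite $W$ the lattice property is due to Björner [Bj], and Conjecture A is classical.
- Wang [W] proved the lattice property for affine groups of rank three. Barkley and Speyer proved it in types $\widetilde A$ and $\widetilde C$ [BS1], and then proved it and Conjecture A for all affine groups [BS2]. Dyer had proved the affine case of Conjecture A in unpublished work.
- Barkley, Defant, Hersh, McCammond, McConville and Speyer proved the lattice property for the universal group of rank three [B1]. They then proved it and Conjecture A for all groups of rank three [B2].
- For arbitrary $W$, the closure of a coclosed set is biclosed if the closure is cofinite (Dyer [D5]), or if the set lies in an inversion set (Gao, Peng and Xu [GPX]).

To my knowledge, neither conjecture was known for any irreducible group of rank at least four that is not finite or affine.

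A finite set $J\subseteq\Phi^+$ is *clean* if, for every $A$ biclosed in $J$, some linear functional is positive on $A$ and negative on $J\setminus A$. Barkley and Speyer call an enumeration of $\Phi^+$ *suitable* if its initial segments meet the rank three root subsystems in clean sets, and the simple roots of each rank two subsystem come first in that subsystem. They constructed suitable orders in finite crystallographic and affine type. They conjectured that every symmetrizable crystallographic root system has one [BS2, Conjecture 1.3].

### New results

Normalize **all** roots so that $\langle\alpha,\alpha\rangle=2$. Call $\Phi$ *admissible* if:

- **(A1)** $|\langle\alpha,\beta\rangle|\in\{0,1,\sqrt2,\sqrt3\}\cup[2,\infty)$ for all roots $\alpha,\beta$;
- **(A2)** no three roots have pairwise products $-1,-1,-\sqrt2$ or $-1,-1,-\sqrt3$.

The rescaled real roots of a symmetrizable Kac–Moody algebra form an admissible system. Indeed, $\langle\alpha,\beta\rangle^2$ and $\langle\alpha,\beta\rangle\langle\beta,\gamma\rangle\langle\gamma,\alpha\rangle$ are then products of Cartan integers. In particular, every Coxeter group with all $m_{st}\in\{2,3,\infty\}$ has an admissible root system.

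**Theorem 1.** *Let $\Phi$ be admissible, of any finite rank. Then the lattice conjecture and Conjecture A hold for $\Phi$.*

Choose a linear functional $h$ that is positive on $\Pi$ and injective on $\Phi$. List $\Phi^+$ as $\beta_1,\beta_2,\dots$ in increasing order of $h$, and put $J_N=\{\beta_1,\dots,\beta_N\}$.

**Theorem 2.** *Let $\Phi$ be admissible. Then $J_N\cap\Psi$ is clean for every $N$ and every root subsystem $\Psi$ of rank at most three. This enumeration is suitable, so the conjecture of Barkley and Speyer is true.*

I do not prove Dyer's conjectures for all Coxeter groups. Section 7 shows that Theorem 2 is false without (A2).

### Method

Dyer and Lehrer [DL] study reflection subgroups through *np subsets*, that is, sets of roots with pairwise nonpositive products. They move a root by reflections until it is obtuse to given roots, and then restrict the resulting np subset through its Gram matrix. We use np subsets for indefinite forms, and some of our steps resemble theirs. A failure of Theorem 2 produces an np pair of roots of equal height. A descent by reflections shows in which direction to deform $h$ (Section 5). The deformation ends at three roots whose Gram matrix is impossible (Section 6).

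The deduction of Theorem 1 from Theorem 2, and the plan of proving cleanliness one root at a time, are due to Barkley and Speyer [BS2]. We include the short deduction for completeness.

## 2. Standard facts

We use based root systems [BD]. Thus $\Pi$ is a finite, positively independent subset of a real vector space $V$ with a symmetric bilinear form. The product of two distinct simple roots is either $-2\cos(\pi/m)$ with $m\ge2$ an integer, or at most $-2$. Reflections are given by $s_\alpha\beta=\beta-\langle\alpha,\beta\rangle\alpha$. Until Section 7, $\Phi$ is admissible.

**(S1) Subsystems** ([D1], [BD]; compare [DL, §4]). The roots of a subgroup generated by $r$ reflections form a based root system $\Psi$, with positive roots $\Psi\cap\Phi^+$. Its simple system is an np subset with at most $r$ elements, and their number is the *rank* of $\Psi$. Clearly $\Psi$ is admissible. In rank three the simple roots are linearly independent, since a root cannot be between two roots and obtuse to both.

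**(S2) Lines** [D2]. A *line* is the set of all roots in a plane spanned by two roots. It is a rank two subsystem, so it has the form $\{\pm x_i:i\in\mathbb Z\}$ with
$$x_{i+1}=kx_i-x_{i-1},\qquad k=\langle x_0,x_1\rangle,\qquad s_{x_i}x_0=-x_{2i}.$$
Any root of the line may be taken as $x_0$, and the reflections in $x_0,x_1$ generate its group. There are two cases:

- $k=2\cos(\pi/m)$ with $m\in\{2,3,4,6\}$, and $x_{i+m}=-x_i$;
- $k\ge2$ and all $\langle x_i,x_j\rangle\ge2$, in which case we write $m=\infty$.

Put $[t]=\sin(t\pi/m)/\sin(\pi/m)$ if $m<\infty$. Put $[t]=t$ if $k=2$, and $[t]=\sinh(t\phi)/\sinh\phi$ if $k=2\cosh\phi>2$. Then $x_i=[i]x_1-[i-1]x_0$.

The positive roots of a line are linearly ordered by betweenness, with its two simple roots at the ends. Every other positive root has both coefficients at least $1$, so it comes after both simple roots in our enumeration. Every finite set of positive roots in a line is clean, since its biclosed subsets are its initial and final segments.

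**(S3) Depth** [BB, §4.6]. For a nonsimple positive root $\beta$ there is a simple root $\alpha$ with $\langle\alpha,\beta\rangle>0$, and $s_\alpha\beta$ is then a positive root of smaller depth. By (A1), $\langle\alpha,\beta\rangle\ge1$. So if $h\ge c>0$ on $\Pi$, then $h(\beta)\ge c\cdot\operatorname{depth}(\beta)$. In particular, the enumeration above exists.

## 3. Theorem 2 implies Theorem 1

Let $A$ be biclosed in $J_{N-1}$, and put $\tau=\beta_N$. Say that $\tau$ is *forced in* if it is between two elements of $A$, and *forced out* if it is between two elements of $J_{N-1}\setminus A$.

**Lemma 3.1.** *The root $\tau$ is not both forced in and forced out. If it is not forced out, then $A\cup\{\tau\}$ is biclosed in $J_N$. If it is not forced in, then $A$ is biclosed in $J_N$.*

*Proof.* Suppose $\tau$ is between $\alpha,\beta\in A$ and between $\gamma,\delta\in J_{N-1}\setminus A$. Each of the two lines involved is generated by $\tau$ and one more root. By (S1), both lie in a subsystem of rank at most three. Theorem 2 gives a functional that is positive on $\alpha,\beta$ and negative on $\gamma,\delta$. It is then both positive and negative on $\tau$, which is absurd.

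Now suppose that $\tau$ is not forced out and that $A\cup\{\tau\}$ is not biclosed. Then some $\gamma\in J_{N-1}\setminus A$ is between $\tau$ and some $\beta\in A$. Both simple roots of this line precede $\gamma$ in the enumeration. So one of them, $\alpha\in J_{N-1}$, makes $\alpha,\tau,\gamma,\beta$ occur in that order on the line. Since $A$ is closed, $\alpha\notin A$. Then $\alpha$ and $\gamma$ force $\tau$ out, a contradiction. The last assertion follows by taking complements. ∎

**Lemma 3.2.** *Let $X\subseteq\Phi^+$ be coclosed. Let $D$ be biclosed in $J_N$, where $N\ge0$, with $X\cap J_N\subseteq D$. Then $\overline{D\cup X}$ is biclosed and meets $J_N$ in $D$.*

*Proof.* Start with $D$ and examine $\beta_{N+1},\beta_{N+2},\dots$ in turn. Include a root exactly when it lies in $X$ or is forced in. A root of $X$ is never forced out, because all excluded roots lie in the closed set $\Phi^+\setminus X$. By Lemma 3.1, every stage is biclosed. So the resulting set $Y$ is biclosed. By construction $D\cup X\subseteq Y\subseteq\overline{D\cup X}$, so $Y=\overline{D\cup X}$. ∎

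*Proof of Theorem 1.* The case $N=0$ of Lemma 3.2 says that closures of coclosed sets are biclosed. Any union of biclosed sets is coclosed, so its closure is their join. This proves the lattice conjecture.

Let $A\subset B$ be biclosed with $|B\setminus A|\ge2$. We find a biclosed set strictly between them. Let $\beta_i,\beta_j$, with $i<j$, be the first two elements of $B\setminus A$.

If $\beta_j$ is not forced in for $B\cap J_{j-1}$, put $D=B\cap J_{j-1}$. Otherwise, if it is not forced out for $A\cap J_{j-1}$, put $D=(A\cap J_{j-1})\cup\{\beta_j\}$. In either case $D$ is biclosed in $J_j$, and Lemma 3.2 shows that $\overline{D\cup A}$ is strictly between $A$ and $B$.

If neither case applies, then $\beta_j$ is between $\beta_i$ and some $\gamma\in A$, and also between $\beta_i$ and some $\delta\notin B$. So either $\gamma$ is between $\beta_j$ and $\delta$, or $\delta$ is between $\beta_j$ and $\gamma$. The first contradicts that $A$ is coclosed, and the second that $B$ is closed.

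A maximal chain of biclosed sets is closed under unions and intersections. So for each $\beta\in\Phi^+$ it has a least member $B_\beta$ containing $\beta$, and a greatest member not containing $\beta$. By what we just proved, these differ only by $\beta$. Ordering the roots by inclusion of the sets $B_\beta$ therefore gives a total order whose initial sections are exactly the members of the chain. ∎

## 4. Reduction of Theorem 2 to a crossing property

By (S1) and (S2), we may assume from now on that **$\Pi$ is a basis of $V$ and $\dim V=3$.** The functional $h$ will now vary.

Let $\mathcal U\subseteq V^*$ be the set of functionals that are positive on all but finitely many positive roots. This is the interior of the Tits cone [V]. It is an open, convex, $W$-invariant cone, and it is covered by closed chambers. The *wall* of a root $\beta$ is $\beta^\perp\subseteq V^*$. For $h\in\mathcal U$ put
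$$I(h)=\{\beta\in\Phi:|h(\beta)|<1\},\qquad E(h)=\{\beta\in\Phi:h(\beta)=1\}.$$

Only finitely many roots take a value in $[-1,1]$ near a given $h\in\mathcal U$. To see this, let $\rho=1$ on $\Pi$, choose $\varepsilon>0$ with $h-\varepsilon\rho\in\mathcal U$, and apply (S3) to $\rho$. We use this local finiteness freely.

The *foot* of $h$ on the wall of $\alpha$ is
$$q_\alpha=\tfrac12(h+h\circ s_\alpha)=h-\tfrac12h(\alpha)\langle\alpha,\cdot\rangle\ \in\ \mathcal U\cap\alpha^\perp .$$

**Lemma 4.1.** *Let $h\in\mathcal U$, and let $\alpha\ne\pm\beta$ be roots.*

- (a) *If $h(\alpha),h(\beta)>0$, then $\langle\alpha,\beta\rangle<h(\alpha)/h(\beta)+h(\beta)/h(\alpha)$.*
- (b) *If $h(\beta)>0$ and $h(\beta)\ge|h(\alpha)|$, then $q_\alpha(\beta)>0$.*
- (c) *If $h(\beta)=1$, $0<h(\alpha)<1$ and $\langle\alpha,\beta\rangle>0$, then $s_\alpha\beta\in I(h)$.*
- (d) *If $h\ge0$ on $\alpha,\beta$ and some element of $\mathcal U$ is negative on both, then $\langle\alpha,\beta\rangle>-2$.*
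- (e) *No root of $E(h)$ is a nonnegative combination of the others. Hence any three distinct roots of $E(h)$ are linearly independent.*

*Proof.* (a) We may assume $\langle\alpha,\beta\rangle\ge2$, so the line through $\alpha,\beta$ is infinite. Let $\gamma,\delta$ be its simple roots with respect to a closed chamber containing $h$. Then $h$ is nonnegative on both and not zero on both. A nonzero vector $a\gamma+b\delta$ of nonpositive norm has $ab>0$, so $h$ does not vanish on it. Hence $h(\beta)\alpha-h(\alpha)\beta$ has positive norm, which is the claim.

(b) We may assume $h(\alpha)>0$. Then (a) gives $\langle\alpha,\beta\rangle h(\alpha)<2h(\beta)$.

(c) By (b), $0<\langle\alpha,\beta\rangle h(\alpha)<2$.

(d) Otherwise infinitely many roots are positive combinations of $\alpha,\beta$. But two elements of $\mathcal U$ have the same sign on all but finitely many roots.

(e) For $\beta\in E(h)$, the foot $q_\beta$ vanishes on $\beta$ and is positive on the rest of $E(h)$, by (b). ∎

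Let $\mu,\tau\in E(h)$ be distinct. By (a), $\langle\mu,\tau\rangle<2$. So their line can be numbered with $x_0=\mu$ and $x_n=-\tau$, where $0<n<m$. Then
$$[i]\,\tau=[n-i]\,\mu-[n]\,x_i,\qquad h(x_i)=\frac{[n/2-i]}{[n/2]}. \tag{1}$$
If $n\ge2$, then $x_1,\dots,x_{n-1}\in I(h)$, and we call $\mu,\tau$ *linked*. If $n=1$, we call them *unlinked*. In that case they are an np pair and a simple system of their line, and the line misses $I(h)$.

A *region* of a finite set of roots is a component of the complement of their walls in the whole of $V^*$. The following statement is proved in Sections 5 and 6.

**Proposition 4.2 (crossing property).** *Let $h\in\mathcal U$ and $E(h)=\{\tau,\sigma\}$, with $\tau,\sigma$ unlinked. Let $v\in V^*$ be nonzero and vanish on $\tau,\sigma$. If a region of $I(h)$ meets both $\tau^\perp$ and $\sigma^\perp$, then it contains $v$ or $-v$.*

**Corollary 4.3.** *Let $h\in\mathcal U$ and $E(h)=\{\tau\}$, and let $R$ be a region of $I(h)$. Then either $R$ meets $\tau^\perp$, or one of $\pm\tau$ is a positive combination of two roots of $I(h)$ that are positive on $R$.*

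*Proof.* We use induction on $|I(h)|$, the empty case being trivial. Perturb $h$ within the affine plane $h(\tau)=1$, without changing $I(h)$ or $E(h)$. We can arrange that $q_\tau$ vanishes on no root of $I(h)$, and that $|E(h+\lambda q_\tau)|\le2$ for all $\lambda\ge0$. This is possible because these paths lie on rays issuing from $\frac12\langle\tau,\cdot\rangle$, and by Lemma 4.1(e) only countably many points of $\mathcal U$ have $|E|\ge3$.

Let $h_0$ be the first point of the path at which $E\ne\{\tau\}$, say $E(h_0)=\{\tau,\sigma\}$. The foot of $h_0$ on $\tau^\perp$ is a positive multiple of $q_\tau$, so $q_\tau(\sigma)>0$. Hence $I(h)=I(h_0)\cup\{\pm\sigma\}$. Just beyond $h_0$ we have $I=I(h_0)$ and $E=\{\tau\}$.

Suppose the second alternative fails for $R$. By induction, the region $R_0\supseteq R$ of $I(h_0)$ contains some $\theta\in\tau^\perp$. We may assume $\theta\notin R$. Then $R_0$ meets $\sigma^\perp$, by convexity.

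If $\tau,\sigma$ were linked at $h_0$, there would be a root $x=a\sigma+b\tau\in I(h_0)$ with $a>0$ and $b\neq0$. Since $\theta(x)=a\theta(\sigma)$ and $\theta\notin R$, the roots $x$ and $-\sigma$ would have the same sign on $R$. Then $b\tau=x+a(-\sigma)$ would give the second alternative.

So $\tau,\sigma$ are unlinked, and the open set $R_0$ contains $v$ or $-v$ by Proposition 4.2. A small perturbation within $\tau^\perp$ gives a point of $R$. ∎

*Proof of Theorem 2.* We use induction on $N$. Let $A$ be biclosed in $J_N$. Scale $h$ so that $\tau=\beta_N$ has $h(\tau)=1$; then $I(h)=\pm J_{N-1}$. By induction, the functionals positive on $A\cap J_{N-1}$ and negative on $J_{N-1}\setminus A$ form a region $R$. If $R$ meets $\tau^\perp$, it contains functionals of either sign on $\tau$, and we are done.

Otherwise, Corollary 4.3 gives a sign $\eta$ and roots $\alpha,\beta\in I(h)$, positive on $R$, such that $\eta\tau$ is a positive combination of $\alpha,\beta$. Let $L$ be their line. By (S2), some functional $f$ separates $A\cap L$ from the rest of $J_N\cap L$, with $f>0$ on $A\cap L$. Then $f(\alpha),f(\beta)>0$, so $f(\tau)$ has sign $\eta$. Hence every functional in $R$ has the required sign on $\tau$. ∎

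## 5. Deforming a counterexample

Suppose a region $R$ violates Proposition 4.2. Then $I(h)\neq\emptyset$, and we can choose $e_1,e_2\in R\cup-R$ with
$$e_1(\tau)=e_2(\sigma)=0,\qquad e_1(\sigma)>0,\quad e_2(\tau)>0. \tag{2}$$
The functionals $e_1,e_2,v$ form a basis of $V^*$. None of them vanishes on a root of $I(h)$. Since $\pm v\notin R$, the product $e_1v$ takes both signs on $I(h)$. The product $e_1e_2$ has constant sign there.

**Lemma 5.1.** *We have $e_1e_2<0$ on $I(h)$.*

*Proof.* Otherwise choose $\mu_1,\mu_2\in I(h)$ on which $e_1,e_2$ are positive, with $v(\mu_1)>0>v(\mu_2)$. By Lemma 4.1(b), every root with $h\ge1$ is positive on the segment $K=[q_{\mu_1},q_{\mu_2}]\subseteq\mathcal U$. So the points of $K$ have the form $ae_1+be_2+tv$ with $a,b>0$. Since $q_{\mu_i}(\mu_i)=0$, we have $t<0$ at $q_{\mu_1}$ and $t>0$ at $q_{\mu_2}$.

The point $z\in K$ with $t=0$ lies on no wall, so it lies in an open chamber $C$. Each $q_{\mu_i}$ lies on a wall, so $C$ has a simple root $\nu_i$ with $q_{\mu_i}(\nu_i)\le0<z(\nu_i)$. Then $\nu_i\in I(h)$, both $e_1,e_2$ are positive on $\nu_i$, and $v(\nu_1)>0>v(\nu_2)$.

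As $C$ is simplicial, its closure contains a nonzero $\omega=ae_1+be_2+tv$ vanishing on $\nu_1$ and $\nu_2$. Here $a,b\ge0$, because $\tau,\sigma$ are positive on $C$. Evaluating at $\nu_1$ gives $t\le0$, and at $\nu_2$ gives $t\ge0$. So $t=0$, and then $a=b=0$, a contradiction. ∎

We must allow more roots of height $1$ during the deformation. Consider a tuple $(h,\tau,\sigma,v,e_1,e_2)$ in which $h\in\mathcal U$, the roots $\tau,\sigma\in E(h)$ are unlinked, $v\neq0$ vanishes on both, and (2) holds. Let $E^+$ and $E^-$ be the sets of roots in $E(h)$ on which $v$ is positive and negative, respectively.

Put $h'=h-\varepsilon v$, with $\varepsilon>0$ sufficiently small. Then $h'$ lies on no wall, $E(h')=\{\tau,\sigma\}$, and
$$I:=I(h')=I(h)\cup\pm E^+.$$
Call the tuple a *configuration* if $e_1e_2<0$ on $I$ and both of the sets
$$I_j=\{\beta\in I:\ v(\beta)>0>e_j(\beta)\}\qquad(j=1,2)$$
are nonempty. The feet of $h$ have the form
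$$q_\tau=a_1e_1+t_1v,\qquad q_\sigma=a_2e_2+t_2v,\qquad a_1,a_2>0. \tag{3}$$
The feet $q'_\tau,q'_\sigma$ of $h'$ have the same form, with $t_j'=t_j-\varepsilon$. Call the configuration *directed* if $t_1,t_2>0$. All these notions are symmetric under exchanging $(\tau,e_1)$ with $(\sigma,e_2)$.

**Lemma 5.2.** *In a configuration, $t_1'$ and $t_2'$ are both positive or both negative. If they are positive, then $q'_\tau$ is positive on some root of $I_1$.*

*Proof.* Choose $d\in I_1$ minimizing the ratio $(e_2(d)-e_1(d))/v(d)$.

Suppose $h'(d)>0$. If $c=\langle d,\tau\rangle>0$, then $cd-\tau=-s_d\tau$ lies in $I$ by Lemma 4.1(c). It lies in $I_1$ and has a smaller ratio, which is impossible. So $\langle d,\tau\rangle\le0$. Hence $q'_\tau(d)>0$, and therefore $t_1'>0$.

Suppose $h'(d)<0$. If $c=-\langle d,\sigma\rangle>0$, then $cd+\sigma=s_d\sigma$ lies in $I$ for the same reason. Both $v$ and $e_2$ are positive on it, so it lies in $I_1$, and again its ratio is smaller. So $\langle d,\sigma\rangle\ge0$. Hence $q'_\sigma(d)<0$, and therefore $t_2'<0$.

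Thus $t_1'>0$ or $t_2'<0$. By symmetry, $t_2'>0$ or $t_1'<0$. Both assertions follow. ∎

By Lemma 5.1, our counterexample is a configuration with $E^\pm=\emptyset$. Replace $h$ by $h'$, and then $v$ by $-v$ if necessary. By Lemma 5.2, this gives a **directed** configuration.

**Lemma 5.3.** *In a directed configuration, $I_1$ and $I_2$ both meet $I(h)$.*

*Proof.* By Lemma 4.1(b), $q_\tau$ is positive on $E^+$, and hence so is $q'_\tau$. By symmetry, it is enough to derive a contradiction from the assumption that $q'_\tau>0$ on $I_1$.

Under this assumption, (3) shows that
$$\text{no }\beta\in I\text{ has }v(\beta)>0\ge q'_\tau(\beta). \tag{4}$$
By (4) and Lemma 4.1(b), $q'_\tau$ lies on no wall except $\tau^\perp$. So some chamber has simple roots $\tau,\nu,\nu'$ with $q'_\tau(\nu),q'_\tau(\nu')>0$. The root $\sigma$ and the roots of $I_1$ are positive for this chamber. Since $e_1$ is positive on $\sigma$ and negative on $I_1$, we may assume $e_1(\nu)<0<e_1(\nu')$.

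Then $v(\nu)>0$ by (3). Also $q'_\sigma(\nu)>0$: this follows from (3) if $\nu\in I$, and from Lemma 4.1(b) otherwise.

Write $\sigma=a\tau+b\nu+c\nu'$, with $a,b\ge0$ and $c>0$. If $b>0$, then applying $v$ and $q'_\sigma$ gives $v(\nu')<0$ and $q'_\sigma(\nu')<0$. The two feet have opposite signs on $\nu'$, so $\nu'\in I$ by Lemma 4.1(b). Then $-\nu'$ contradicts (4).

So $b=0$. Since $\tau,\sigma$ form a simple system of their line, $\nu'=\sigma$. All roots with $v>0$ are now positive for the chamber, so $I_2\ne\emptyset$ forces $e_2(\nu)<0$. Thus $e_1(\nu)e_2(\nu)>0$, so $\nu\notin I$. Lemma 4.1(b) then gives $h'(\nu)\ge1$. So $h'\ge1$ on all three simple roots, and $I=\emptyset$ by (S3). This is a contradiction. ∎

In a directed configuration, (3) and Lemma 4.1(b) give
$$e_1(\mu)>0\quad\text{and}\quad e_2(\mu)>0\qquad\text{for all }\mu\in E^-. \tag{5}$$
We now define two moves, each producing a new directed configuration.

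**Slide.** Suppose $E^-=\emptyset$. For small $\lambda>0$ we have $E(h+\lambda v)=\{\tau,\sigma\}$ and $I(h+\lambda v)=I(h)$. Let $(0,\lambda_0)$ be the maximal interval on which this holds. It is bounded, since $v$ does not vanish on the nonempty set $I(h)$.

Put $h_0=h+\lambda_0v$. Every root with $h\ge1$ has $h_0\ge1$, so $h_0\in\mathcal U$. Replace $h$ by $h_0$. The new set $I$ is the old $I(h)$, so the result is a configuration by Lemma 5.3. It is directed because $t_1,t_2$ have increased. By maximality, $E(h_0)\ne\{\tau,\sigma\}$. So either $I(h_0)\subsetneq I(h)$, or the new $E^-$ is nonempty.

**Exchange.** Suppose some $\mu\in E^-$ is unlinked to one of $\tau,\sigma$, say to $\tau$. Choose $c,c'>0$ so that
$$\tilde v=v+cq_\tau\quad\text{and}\quad\tilde e_2=e_2-c'e_1$$
vanish on $\mu$. Pass to $(h,\tau,\mu,\tilde v,e_1,\tilde e_2)$, whose data we mark with tildes. Condition (2) holds by (5). Since $\tilde v>v$ on $E(h)\setminus\{\tau\}$, we have $\tilde E^-\subsetneq E^-$ and $\tilde E^+\supseteq E^+\cup\{\sigma\}$.

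Clearly $e_1\tilde e_2<0$ on $I$. Take $\beta\in\tilde E^+\setminus E^+$ and write $\beta=b_1\tau+b_2\mu+b_3\sigma$. From $v(\beta)\le0<\tilde v(\beta)$ we get $b_2\ge0$ and $b_3>0$. Then $b_1\le0$ by Lemma 4.1(e). So $e_1(\beta)>0>\tilde e_2(\beta)$. Hence $e_1\tilde e_2<0$ on $\tilde I$.

The set $\tilde I_2$ contains $\sigma$, and $\tilde I_1$ contains the root supplied by Lemma 5.2. So we have a configuration. Finally, $(1+ct_1)q_\tau=a_1e_1+t_1\tilde v$ gives $\tilde t_1>0$. By Lemma 5.2, the configuration is directed.

**Lemma 5.4.** *There is no infinite sequence of moves.*

*Proof.* No move enlarges $I(h)$, so along an infinite sequence it is eventually a fixed set $I_0$. From then on, every slide is followed by an exchange. Exchanges shrink $E^-$, so there are infinitely many slides.

The set $\{e_1\ge0,\ e_2\ge0\}\subseteq V$ always contains the current pair $\{\tau,\sigma\}$. It never grows, and an exchange removes the discarded root from it. So these slides all use different pairs.

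In each of these slides choose a point $f$ on no wall, with $I(f)=I_0$ and $E(f)=\{\tau,\sigma\}$. Roots outside $I_0$ never change sign, so these points lie in finitely many chambers. By (S3), each of $\tau,\sigma$ is either simple for the chamber of $f$, or equal to $s_\alpha\beta$ with $\alpha,\beta\in I_0$. This leaves only finitely many pairs, a contradiction. ∎

We therefore reach a directed configuration to which neither move applies. In it, **some $\mu\in E^-$ is linked to both $\tau$ and $\sigma$.**

## 6. The final configuration is impossible

Number the two lines through $\mu$ as in (1):
$$x_0=y_0=\mu,\qquad x_n=-\tau,\qquad y_{n'}=-\sigma,\qquad n,n'\ge2.$$
Put
$$x=x_1,\quad y=y_1,\quad k=\langle x,\mu\rangle,\quad k'=\langle y,\mu\rangle,\quad g=\langle x,y\rangle.$$
Let $\Lambda_i=[n]/[n-i]$ and $\Lambda=\Lambda_1$. Let $\Lambda'$ be the analogue of $\Lambda$ for the second line. By (1), $\tau$ is a positive multiple of $\mu-\Lambda_ix_i$ for $0<i<n$, and $\sigma$ is a positive multiple of $\mu-\Lambda'y$.

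For $0<i<n$ and $0<j<n'$, the roots $x_i,y_j$ lie in $I(h)$. By (1), both $v$ and $q_\mu$ are negative on them. By (1) and (5),
$$e_1(x_i)>0>e_2(x_i),\qquad e_2(y_j)>0>e_1(y_j).$$

**Lemma 6.1.** *If $\alpha\in I(h)$ has $h(\alpha)\ge0$, $v(\alpha)<0$ and $e_1(\alpha)>0$, then $e_1(s_\alpha\sigma)<0$.*

*Proof.* We have $0<h'(\alpha)<1$ and $e_2(\alpha)<0$. By (3), $q'_\sigma(\alpha)<0$, so $\langle\alpha,\sigma\rangle>0$. By Lemma 4.1(c), $s_\alpha\sigma\in I$. Since $e_2(s_\alpha\sigma)>0$, we get $e_1(s_\alpha\sigma)<0$. ∎

Apply this to $x_i$ with $0<i\le n/2$. The root $s_{x_i}\sigma$ is a positive multiple of
$$\mu-\bigl(\langle x_i,\mu\rangle-\Lambda'\langle x_i,y\rangle\bigr)x_i-\Lambda'y .$$
Since $e_1(\mu)=\Lambda_ie_1(x_i)$ and $e_1(y)<0$, we obtain
$$\Lambda'\langle x_i,y\rangle<\langle x_i,\mu\rangle-\Lambda_i\qquad(0<i\le n/2). \tag{6}$$

**Lemma 6.2.** *If $n'\ge3$ and $0<i\le n/2$, then $\langle x_i,y\rangle\ge0$.*

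*Proof.* Since $n'\ge3$, we have $k'\ge\sqrt2$. Also $h(y_1)+h(y_2)\ge0$ by (1), which means $h(y)\ge1/(1+k')$. Put $\kappa=\langle x_i,\mu\rangle$. This is positive, because $q_\mu(x_i)<0\le h(x_i)$.

Suppose $c=-\langle x_i,y\rangle>0$. The root $\beta=y+cx_i$ has $q_\mu(\beta)<0$, so $h(\beta)<1$ by Lemma 4.1(b). Also $h(\beta)\ge1/(1+k')$. Lemma 4.1(a) gives
$$k'+c\kappa=\langle\beta,\mu\rangle<h(\beta)+\frac1{h(\beta)}\le 1+k'+\frac1{1+k'}\le k'+\sqrt2 .$$
By (A1), $c=\kappa=1$. The np subset $\{\mu,-x_i,-y\}$ then has products $-1,-1,-k'$. So $k'\ge2$ by (A1) and (A2).

Consider the root $\gamma=-s_ys_{x_i}\mu=x_i+(1+k')y-\mu$. It satisfies $h(\gamma)\ge0>q_\mu(\gamma)$ and $\langle\gamma,x_i\rangle=-k'\le-2$. This contradicts Lemma 4.1(d). ∎

If $n$ is even, then $\tau=s_{x_{n/2}}\mu$. So the right side of (6) vanishes for $i=n/2$, and Lemma 6.2 forces $n'=2$. By symmetry we then have $n=2$. Hence either $n=n'=2$, or both are odd.

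**Case 1: $n=n'=2$.** Here $h(x)=h(y)=0$, $\tau=s_x\mu$ and $\sigma=s_y\mu$. By (6) and Lemma 4.1(d), $-2<g<0$. By (A1), $x,y$ are the simple roots of a finite dihedral root system. List its positive roots in their linear order:
$$\gamma_1=x,\quad\gamma_2=s_xy,\quad\dots,\quad\gamma_r=y.$$
On each of them $h=0$, $v<0$ and $\langle\cdot,\mu\rangle>0$. In particular they all lie in $I$.

Choose $j$ with $e_1(\gamma_j)>0>e_1(\gamma_{j+1})$. Since $s_{\gamma_j}s_{\gamma_{j+1}}=s_ys_x$, we may define
$$\nu=s_{\gamma_{j+1}}\tau=s_{\gamma_j}\sigma .$$
As $\gamma_{j+1}\ne x$, we have $\langle\gamma_{j+1},\tau\rangle=\langle s_x\gamma_{j+1},\mu\rangle>0$. Likewise $\langle\gamma_j,\sigma\rangle>0$. So $h(\nu)=1$ and $v(\nu)>0$, which gives $\nu\in E^+\subseteq I$. But the first expression for $\nu$ gives $e_1(\nu)>0$, and the second gives $e_2(\nu)>0$. This is a contradiction.

**Case 2: $n,n'\ge3$ are odd.** Inequality (6), its symmetric version and Lemma 6.2 give
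$$g\ge0,\qquad g\Lambda'<k-\Lambda,\qquad g\Lambda<k'-\Lambda'. \tag{7}$$
Applying Lemma 6.2 to $x_2=kx-\mu$ also gives
$$kg\ge k'\quad\text{if }n\ge5. \tag{8}$$
The possibilities for either line are as follows.

| $(m,n)$ | $k$ | $\Lambda$ | $k-\Lambda$ | $k\Lambda$ |
|---|---|---|---|---|
| $(4,3)$ | $\sqrt2$ | $1/\sqrt2$ | $1/\sqrt2$ | $1$ |
| $(6,3)$ | $\sqrt3$ | $2/\sqrt3$ | $1/\sqrt3$ | $2$ |
| $(6,5)$ | $\sqrt3$ | $1/\sqrt3$ | $2/\sqrt3$ | $1$ |
| $m=\infty$ | $\ge2$ | $>1$ | $[n-2]/[n-1]<1$ | $>2$ |

Suppose one line, say the first, has type $(6,5)$. By (7) and (8), $g>0$ and $k'\Lambda'\le\sqrt3\,g\Lambda'<2$. So $k'\Lambda'=1$. Then
$$\langle\mu-\Lambda x,\ \mu-\Lambda'y\rangle=2-k\Lambda-k'\Lambda'+g\Lambda\Lambda'>0 .$$
Thus $\langle\tau,\sigma\rangle>0$, whereas $\tau,\sigma$ are an np pair.

So neither line has type $(6,5)$. Then $k-\Lambda\le\Lambda$ and $k'-\Lambda'\le\Lambda'$. By (7), $0\le g<1$, so $g=0$ by (A1). By (8) and symmetry, $n=n'=3$. Therefore
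$$\tau=k\mu-(k^2-1)x,\qquad \sigma=k'\mu-(k'^2-1)y,$$
and $h(x)=1/(k+1)$, $h(y)=1/(k'+1)$.

Consider the root $\alpha=-s_xs_y\mu=kx+k'y-\mu$. We have
$$h(\alpha)=\frac{k}{k+1}+\frac{k'}{k'+1}-1\in(0,1),\qquad 
v(\alpha)=\Bigl(\frac{k^2}{k^2-1}+\frac{k'^2}{k'^2-1}-1\Bigr)v(\mu)<0 .$$
So $\alpha\in I(h)$, and by symmetry we may assume $e_1(\alpha)>0$. Lemma 6.1 gives $e_1(s_\alpha\sigma)<0$. On the other hand, $\langle\alpha,\sigma\rangle=k'(k^2-1)$, so
$$s_\alpha\sigma=kk'\,\tau-(k^2k'^2-1)\,y .$$
Since $e_1(\tau)=0$ and $e_1(y)<0$, this gives $e_1(s_\alpha\sigma)>0$, a contradiction.

This proves Proposition 4.2, and with it Theorems 1 and 2. ∎

## 7. Theorem 2 fails without (A2)

Take the $(3,3,4)$ triangle group. Its simple roots $a,b,c$ satisfy $\langle a,b\rangle=\langle b,c\rangle=-1$ and $\langle a,c\rangle=-r$, where $r=\sqrt2$. Write $(X,Y,Z)$ for $Xa+Yb+Zc$, and put
$$\mu=(r,\,1+r,\,1),\qquad\sigma=(1,\,1+r,\,r),\qquad\tau=s_a\mu=\mu+a.$$
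Generating roots by depth shows that those with $0\le Y\le1+r$ are the eight roots of $\langle s_a,s_c\rangle$, together with the orbits of $b$, $\mu$ and $\sigma$ under this group. Each of these orbits has eight elements.

Let $h$ be a generic functional very close to $Y-\varepsilon(X+2Z)$, with $\varepsilon>0$ small, and use the positive system defined by $h$. The set $J$ of positive roots lower than $\mu$ consists, up to sign, of all the listed roots except $\mu$.

Direct evaluation shows that
$$\theta_1=-X+0.02\,Y+0.64\,Z\qquad\text{and}\qquad\theta_2=-X+0.9\,Y+0.3\,Z$$
have the same nonzero signs on $J\setminus\{\tau,\sigma\}$. On both $\tau$ and $\sigma$ we have $\theta_1<0<\theta_2$. The plane spanned by $\tau,\sigma$ is $X+(2+r)Z=(1+r)Y$, and it contains no third root of $J$.

Put $A=\{\beta\in J:\theta_1(\beta)>0\}\cup\{\tau\}$. On every collinear triple in $J$, the set $A$ is cut out by $\theta_1$ or by $\theta_2$. So $A$ is biclosed in $J$. But $A$ contains $\tau$ and $-a$, it omits $\sigma$ and $a+b$, and
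$$r\tau+r(-a)=\sigma+(a+b).$$
So $J$ is not clean. This is a limit of the height order only: the lattice property and Conjecture A hold for this group by [B2].
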